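\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The singular set of two-phase Hele-Shaw and Stefan flows]{A sharp bound for the singular set of two-phase Hele-Shaw and Stefan flows via dissipation of a nonlocal perimeter}
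\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a partial regularity theorem for general weak solutions of the two-phase Hele-Shaw and Stefan problems in $\R^d$, with no graph, flatness, monotonicity or nondegeneracy assumption. Outside a closed singular set the free boundary is $C^{1,\alpha}$ in space. The set of all positions at which a singularity ever occurs has locally finite $(d-1)$-dimensional Minkowski content, and the exponent $d-1$ is optimal. At almost every time, the singular points that are not critical points of the solution form a set of dimension at most $d-2$. The main tool is an $\ep$-regularity criterion in terms of the loss in the $L^1$ contraction between a solution and its translates.
\end{abstract}

\keywords{Free boundaries, Hele-Shaw, two-phase Stefan problem, partial regularity, Kato inequality, nonlocal perimeter}
\subjclass[2020]{35R35, 35B65, 35K65, 76D27, 80A22}
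\maketitle

\section{Introduction}\label{sec:intro}

We pursue two aims. One is to bound the singular set of two-phase flows of Hele-Shaw type when nothing is assumed about the geometry of the interface. The other is to identify the mechanism behind the bound: these flows dissipate a nonlocal perimeter, and each singularity uses up a definite amount of it at every scale. Our starting point is the work of Abedin and Schwab \cite{AS}, who proved $C^{1,\gamma}$ regularity for two-phase Hele-Shaw interfaces that are assumed to remain global $C^{1,\mathrm{Dini}}$ graphs. They asked for a theory without the global graph assumption, and for an extension to Stefan problems. We address both questions for the classical balance law.

Let $\Omega\subset\R^d$ be open, $d\ge2$. The flows in question are
\begin{equation}\label{eq:classical}
\begin{cases}
c_+\partial_tU=\Delta U&\text{in }\{U>0\},\\
c_-\partial_tU=\Delta U&\text{in }\{U<0\},\\
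\text{normal velocity}=|\nabla U^+|-|\nabla U^-|&\text{on the interface}.
\end{cases}
\end{equation}
Either $c_+=c_-=0$ (\emph{the Hele-Shaw case}) or $c_+,c_->0$ (\emph{the Stefan case}). Different conductivities are removed by multiplying $U^+$ and $U^-$ by constants. The Hele-Shaw case is the problem of \cite{AS} with $G(a,b)=a-b$ and $A_1=A_2=\mathrm{Id}$.

Interfaces can collide and change topology, so we use the standard weak formulation. Put $\beta(u)=c_+u^+-c_-u^-$. A subscript $t$ always denotes a time slice.

\begin{definition}\label{def:sol}
A pair $(U,\chi)$ on $\Omega\times[0,T]$ is \emph{admissible} if $U\in L^2(0,T;H^1_{\rm loc}(\Omega))$, the function $\beta(U)$ is continuous, $t\mapsto\chi_t$ is weakly-$*$ continuous, and
\[
0\le\chi\le1,\qquad \chi=1\text{ a.e. on }\{U>0\},\qquad\chi=0\text{ a.e. on }\{U<0\}.
\]
It is a \emph{solution} if, in the sense of distributions,
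\begin{equation}\label{eq:weak}
\partial_t\big(\chi+\beta(U)\big)=\Delta U.
\end{equation}
\end{definition}

No lateral boundary condition is imposed. Continuity of $\beta(U)$ is an empty requirement in the Hele-Shaw case. In the Stefan case it holds for bounded weak solutions with continuous initial temperature \cite{CE,DiB}.

The \emph{free boundary} $\Gamma_t$ is the set of points of $\Omega$ that have no neighborhood in which $\chi_t\equiv0$ or $\chi_t\equiv1$. Fix the exponent $\alpha=\alpha(d)\in(0,1)$ of Proposition \ref{prop:pointwise}. A point of $\Omega\times(0,T]$ is \emph{regular} if it has a relative neighborhood in which $\chi\equiv0$, or $\chi\equiv1$, or, in suitable orthonormal coordinates $X=(x,y)\in\R^{d-1}\times\R$,
\[
\chi=\one_{\{y<f(x,t)\}},\qquad f\text{ continuous},\qquad\sup_t\|f(\cdot,t)\|_{C^{1,\alpha}}<\infty.
\]
The remaining points form the relatively closed \emph{singular set} $\Sigma$, with time slices $\Sigma_t$. We write $\pi(\Sigma)=\bigcup_t\Sigma_t$ for its projection to space. On the initial data we assume only that
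\begin{equation}\label{eq:data}
\beta(U_0)\in BV_{\rm loc}(\Omega),\qquad
|\{X\in\K:\dist(X,\Gamma_0)<r\}|\le C_\K\,r
\end{equation}
for all compact $\K\subset\Omega$ and $r>0$. Every Lipschitz hypersurface $\Gamma_0$ satisfies the second condition.

Our main result says that the singularities from all times together occupy no more room than one hypersurface.

\begin{theorem}\label{thm:main}
Let $(U,\chi)$ be a solution, in the Hele-Shaw or the Stefan case, that satisfies \eqref{eq:data}. For every compact $\K\subset\Omega$ there is $C<\infty$ such that:
\begin{enumerate}[(i)]
\item $|\{X:\dist(X,\pi(\Sigma)\cap\K)<r\}|\le Cr$ for $0<r<1$, and in particular
\[
\Hd(\pi(\Sigma)\cap\K)<\infty;
\]
\item $\Hd(\Gamma_t\cap\K)\le C$ for every $t\in(0,T]$.
\end{enumerate}
\end{theorem}

The second result concerns time slices. It is stated using what we call the \emph{activity},
\begin{equation}\label{eq:act}
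\A(X,r;s,t)=\frac1{r^2}\int_s^t\fint_{B_r(X)}|U|.
\end{equation}
This is the natural clock for the flow: moving a front across $B_r(X)$ takes an activity of order one. We call $(X,t)$ \emph{critical} if $\A(X,r;t-r,t)\to0$ as $r\to0$, which means that the average of $|U|$ on $B_r(X)\times(t-r,t)$ is $o(r)$. We call it \emph{stagnant} if $\liminf_{r\to0}\A(X,r;s,t)<\infty$ for some $s<t$. At a stagnant point $U$ vanishes to second order, along a sequence of radii, for a whole interval of time.

\begin{theorem}\label{thm:slices}
Under the assumptions of Theorem \ref{thm:main}:
\begin{enumerate}[(i)]
\item The non-critical points of $\Sigma$ form a set of Hausdorff dimension at most $d-1$ in $\R^{d+1}$. For a.e.\ $t$, the slice of this set has dimension at most $d-2$.
\item For a.e.\ $t$, $\Hd$-almost every point of $\Gamma_t$ is regular or stagnant.
\end{enumerate}
\end{theorem}

One ingredient is a local regularity theorem for flat interfaces. It does not require the interface to be a graph, even locally. It makes no pointwise assumption on the gradient of either phase.

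\begin{theorem}\label{thm:flat}
For each $\Lambda\ge1$ there is $\delta=\delta(d,c_\pm,\Lambda)>0$ with the following property. Let $(U,\chi)$ be a solution in $B_3\times[0,T]$ with $\chi_0\in\{0,1\}$ a.e., $|\beta(U)|\le\delta$, and
\[
\A(0,\tfrac12;0,T)\ge\Lambda^{-1},\qquad\A(0,3;0,T)\le\Lambda.
\]
Suppose that for each $t$ there is $\lambda(t)\in[-\frac1{32},\frac1{32}]$ with $\chi_t=1$ on $\{y<\lambda(t)-\delta\}$ and $\chi_t=0$ on $\{y>\lambda(t)+\delta\}$. Then every point of $B_{1/2}\times\{T\}$ is regular.
\end{theorem}

\begin{rem}
Two colliding planar fronts show that $d-1$ cannot be lowered in Theorem \ref{thm:main}(i) or in Theorem \ref{thm:slices}(i); see Section \ref{sec:examples}. The results are local. If $\chi_0$ is arbitrary, they apply in $\Omega\setminus\Gamma_0$, where the second condition in \eqref{eq:data} is empty.
\end{rem}

The proof runs as follows. The $L^1$ distance between $\chi+\beta(U)$ and its translate by $h$ decreases in time, up to boundary terms. We call the loss $\D_h$. It is a nonnegative measure of mass $O(|h|)$. We show that the interface is flat in a ball of radius $r$ unless $\D_h$, averaged over $|h|\lesssim r$, has mass at least $cr^d$ nearby. Flat interfaces are regular, so only $O(r^{1-d})$ balls of radius $r$ can ever contain a singularity.

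\section{Some History and Related Results}\label{sec:history}

\subsection{One-phase problems}
When $U\ge0$, the interface moves in one direction and the time integral of $U$ solves an obstacle problem. Caffarelli's theory \cite{Caf77,Caf98} then divides the free boundary into regular and singular points. Figalli, Ros-Oton and Serra proved that the singular set of the one-phase Stefan problem has parabolic dimension at most $d-1$ \cite{FRS2}, and they estimated the set of singular times for planar Hele-Shaw flow \cite{FRS1}. Collins, Kim and Munoz \cite{CKM} describe the singularities of one-phase Hele-Shaw flow with a source. With two phases the front can pass through a point any number of times, and the reduction to an obstacle problem is lost.

\subsection{Two-phase problems}
The regularity theory for the two-phase Stefan interface has relied on geometric hypotheses. Athanasopoulos, Caffarelli and Salsa treated Lipschitz interfaces under a nondegeneracy condition, as well as flat ones \cite{ACS2,ACS3}. They also showed that corners can persist. Choi and Kim \cite{CK} studied regularization from Lipschitz initial data. Ferrari, Giovagnoli and Jesus \cite{FGJ} analyze the linearized problem for flat fronts with sources when both fluxes are bounded below, and they describe the general flat case as open. Kriventsov and Weiss \cite{KW} classify radial singularities. For general weak solutions, the temperature is continuous \cite{CE,DiB} and mushy regions do not grow \cite{GZ}. Paiano and Velichkov \cite{PV} recently obtained bounds on the displacement of the phases. We know of no earlier bound below $d$ on the dimension of $\pi(\Sigma)$ for general solutions of either two-phase problem.

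\subsection{Integro-differential methods and improvement of flatness}
Chang-Lara, Guillen and Schwab \cite{CLGS} rewrote Hele-Shaw flows of graphs as nonlocal parabolic equations, and \cite{AS} applied Krylov--Safonov theory to those equations. Both papers allow more general balance laws than ours. Section \ref{sec:HS} follows the method of De Silva \cite{DS}. For one phase, that method was adapted to Hele-Shaw flow by Chang-Lara and Guillen \cite{CLG}, who obtained a fractional heat equation in the limit, and to the Stefan problem by De Silva, Forcillo and Savin \cite{DFS}. Our barrier uses the ordinary differential equation from Silvestre's oscillation lemma \cite{Sil}.

\subsection{Dissipation and partial regularity}
The overall plan, an $\ep$-regularity criterion together with a finite dissipation measure, is that of Caffarelli, Kohn and Nirenberg \cite{CKN} and of Brakke \cite{Bra}. The $L^1$ contraction is classical; we derive the form we need by doubling variables, as in Otto \cite{Otto} and Carrillo \cite{Car}. Rigidity in the absence of entropy production plays a similar role for conservation laws \cite{DOW}. Comparison with translates gives flatness for stable nonlocal minimal surfaces in \cite{CSV}. The new point here is that the loss in the $L^1$ contraction controls the regularity of the interface in \eqref{eq:classical}.

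\section{Notation and Conventions}

\begin{itemize}
\item Universal constants $c,C$ depend only on $d$ and $c_\pm$. Balls are spatial, and $\fint$ denotes an average.
\item $U^h(X,t)=U(X+h,t)$, and likewise for $\chi^h$.
\item $W^\pm_{s,t}=\int_s^tU^\pm$ and $w_{s,t}=W^+_{s,t}-W^-_{s,t}$. By \eqref{eq:weak},
\begin{equation}\label{eq:w}
\Delta w_{s,t}=\chi_t-\chi_s+\beta(U_t)-\beta(U_s).
\end{equation}
\item $\gamma$ is an upper bound for $|\beta(U)|$ on the cylinder under discussion.
\item A solution is \emph{sharp} if $\chi_t\in\{0,1\}$ a.e., for every $t$.
\item Suprema and infima of families of measurable functions are taken in the lattice sense.
\item The equation is invariant under rigid motions, under the scaling $(X,t)\mapsto(rX,r^2t)$, which preserves $\A$ and $\gamma$, and under the \emph{exchange of phases} $(U,\chi)\mapsto(-U,1-\chi)$.
\item In the Hele-Shaw case it is also invariant under $U\mapsto\theta'(t)U(X,\theta(t))$, $\chi\mapsto\chi(X,\theta(t))$, for increasing bi-Lipschitz $\theta$. In particular it is invariant under $U\mapsto r^{-1}U(rX,rt)$.
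\end{itemize}

\section{Background Results on Weak Solutions and Harmonic Functions}\label{sec:tools}

Lemmas \ref{lem:kato} and \ref{lem:static} are proved in the Appendix.

\subsection{Kato's inequality}
An admissible pair is a \emph{subsolution} if, for every bounded Lipschitz $S\ge0$ and with $\beta_S(u)=\int_0^uS\,d\beta$,
\begin{equation}\label{eq:renorm}
\partial_t\big(\beta_S(U)+S(0)\chi\big)\le\dv(S(U)\nabla U)-S'(U)|\nabla U|^2.
\end{equation}
It is a \emph{supersolution} if the reverse inequality holds.

\begin{lemma}\label{lem:kato}
Solutions are both subsolutions and supersolutions. If $(U,\chi)$ is a subsolution, $(V,\xi)$ is a supersolution, and $E=\chi(1-\xi)+(\beta(U)-\beta(V))^+$, then for all $s<t$,
\[
\Delta\int_s^t(U-V)^+\ge E_t-E_s\qquad\text{in }\Omega.
\]
\end{lemma}

\begin{corollary}\label{cor:basic}
\begin{enumerate}[(i)]
\item In the Hele-Shaw case of Lemma \ref{lem:kato}, suppose that $\Omega$ is bounded, $(U-V)^+\in L^2(0,T;H^1_0(\Omega))$ and $E_0=0$. Then $U\le V$ and $E=0$.
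\item A solution with $\chi_0\in\{0,1\}$ a.e.\ is sharp.
\item For a solution and $s\le t_1\le t_2\le t$,
\begin{equation}\label{eq:W}
\Delta W^+_{s,t}\ge\chi_{t_2}-\chi_{t_1}-\beta(U_s)^+.
\end{equation}
\item For a solution in $B_r\times[s,t]$, we have $c_\pm\partial_tU^\pm\le\Delta U^\pm$ and
\begin{equation}\label{eq:sup}
\int_s^t\sup_{B_{r/2}}|U|\le Cr^2\big(\A(0,r;s,t)+\gamma\big).
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), $\int_0^t(U-V)^+$ is nonnegative, subharmonic and in $H^1_0$. So it vanishes, and then so does $E_t$. For (ii), take $(V,\xi)=(U,\chi)$. For (iii), take $(V,\xi)=(0,0)$ on $[t_1,t_2]$ and $(V,\xi)=(0,1)$ on the other two intervals, and add. The choice $(0,1)$ and the exchange of phases also give the differential inequalities in (iv). Then \eqref{eq:sup} follows by integrating the local maximum principle in time. In the Stefan case we use $|U|\le C\gamma$ on $[s,s+r^2]$.
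\end{proof}

\subsection{Existence for Hele-Shaw flow}

\begin{lemma}\label{lem:exist}
Let $B$ be a ball, let $0\le\xi_0\le1$, and let $g:[0,T]\to H^1(B)$ be piecewise constant. There is a Hele-Shaw solution $(V,\xi)$ with initial value $\xi_0$ and $V-g\in L^2(0,T;H_0^1(B))$.
\end{lemma}

\begin{proof}
We may assume that $g$ is harmonic and independent of time. On $H^{-1}(B)$ let $\Phi(\xi)=-\int g\xi$ if $0\le\xi\le1$, and $\Phi(\xi)=\infty$ otherwise. This functional is convex and lower semicontinuous, and $\Phi(\xi_0)<\infty$. By \cite[Theorem 3.6]{Bre}, its gradient flow from $\xi_0$ exists and satisfies $\partial_t\xi\in L^2(0,T;H^{-1})$. Put $V=g+\Delta^{-1}\partial_t\xi$, with the Dirichlet Laplacian. The inclusion $-\partial_t\xi\in\partial\Phi(\xi)$ says that $\int V(\eta-\xi)\le0$ whenever $0\le\eta\le1$. Hence $(V,\xi)$ is admissible.
\end{proof}

\subsection{Harmonic functions near a flat boundary}
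In the next lemma, $u$ is only known to be almost subharmonic in the strip $|y-\lambda|\le\delta$. It may be much larger there than in the bulk.

\begin{lemma}\label{lem:static}
Fix $k\in\mathbb N$ and $|\lambda|\le\frac18$, and let $\delta\le\delta(d,k)$. Let $0\le u\in H^1_{\rm loc}(B_2)$ and $m=u(-e_d/2)>0$. Suppose that $\int_{B_2}u\le\delta^{-k}m$ and
\[
\Delta u\ge-\delta m\ \text{ in }B_2,\qquad|\Delta u|\le\delta m\ \text{ in }\{y<\lambda-\delta\},\qquad u=0\ \text{ in }\{y>\lambda+\delta\}.
\]
Then, with $C=C(d,k)$, there is $A\in[m/C,Cm]$ such that
\[
|u-A(\lambda-y)^+|\le CA\big(\delta+|X-\lambda e_d|^2\big)\qquad\text{in }B_1.
\]
\end{lemma}

\section{A Clearing Lemma}\label{sec:clearing}

We will need to pass from a phase having small volume to its being absent. This fails in general, since small droplets can rest forever in a region where $U=0$. It holds if there were no droplets initially, or if the other phase is active. Part (a) below is Caffarelli's nondegeneracy argument for the obstacle problem \cite{Caf98}.

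\begin{lemma}\label{lem:clear}
There is $\kappa=\kappa(d)>0$ with the following property. Let $(U,\chi)$ be a sharp solution in $B_r(Y)\times[s,t]$, with $\gamma\le\kappa^2$ and $\fint_{B_r(Y)}W^+_{s,t}\le\kappa r^2$. Assume one of the following:
\begin{enumerate}[(a)]
\item $\chi_s=0$ in $B_r(Y)$;
\item $\fint_{B_r(Y)}\chi_s\le\kappa$ and $\fint_{B_{r/4}(Y)}W^-_{s,t}\ge r^2/2$.
\end{enumerate}
Then $\chi_t=0$ in $B_{r/8}(Y)$.
\end{lemma}

\begin{proof}
Let $Y=0$, $r=1$, $W=W^+_{s,t}$ and $\bar\chi=\sup_{t'\in[s,t]}\chi_{t'}$. Then $\bar\chi=1$ on $\{W>0\}$. By \eqref{eq:W},
\begin{equation}\label{eq:barchi}
\Delta W\ge\bar\chi-\chi_s-\beta(U_s)^+\ge-\gamma.
\end{equation}
In particular $W\le C\kappa$ in $B_{7/8}$.

In case (a), $\Delta W\ge\bar\chi\ge\one_{\{W>0\}}$. For $Y'\in B_{1/2}$ and small $\kappa$, the maximum principle gives $W\le|X-Y'|^2/2d$ in $B_{1/4}(Y')$. Thus $W=0$ in $B_{1/2}$, and therefore $\bar\chi=0$ there.

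In case (b), testing \eqref{eq:barchi} with a cutoff gives
\begin{equation}\label{eq:small}
\int_{B_{7/8}}\bar\chi\le C\kappa,\qquad\text{and hence}\qquad\int_{B_{7/8}}W\le C\kappa^2.
\end{equation}
For $t'\in[s,t]$ we have $-w_{s,t'}\ge-C\kappa$ and $|\Delta w_{s,t'}|\le\bar\chi+2\gamma$ in $B_{7/8}$. By the Harnack inequality with right side in $L^d$,
\[
\sup_{B_{1/2}}(-w_{s,t'})\le C\inf_{B_{1/2}}(-w_{s,t'})+C\kappa^{1/d}.
\]
For small $\kappa$, it follows that $-w_{s,t}\ge c_0(d)>0$ in $B_{1/2}$. The infimum is continuous in $t'$, so it equals $\kappa$ at some $s'\in(s,t)$. Then
\[
W^-_{s',t}\ge-w_{s',t}\ge c_0-C\kappa^{1/d}\ge c_0/2\qquad\text{in }B_{1/2}.
\]
Since $W^-_{s,s'}>0$ in $B_{1/2}$, we have $\inf_{t'\in[s,s']}\chi_{t'}=0$ there. So \eqref{eq:W} with $t_2=s'$ gives $\Delta W\ge\chi_{s'}-\gamma$ in $B_{1/2}$. With \eqref{eq:small}, this yields $\int_{B_{1/4}}\chi_{s'}\le C\kappa^2$.

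Let $\theta=\min\{\frac18,\sqrt{c_0}\}$. If $\kappa$ is small, all the hypotheses of case (b) now hold in $B_\theta(Y')\times[s',t]$, for every $Y'\in B_{1/8}$. Iterate with center $Y'$. By \eqref{eq:small}, $\fint_{B_{\theta^j/2}(Y')}\chi_t\le C\kappa<\frac12$ for all $j\ge1$. Since $\chi_t\in\{0,1\}$, the Lebesgue density theorem finishes the proof.
\end{proof}

\section{Improvement of Flatness for Hele-Shaw Flow}\label{sec:HS}

In this section $c_\pm=0$. A \emph{planar solution} is a pair
\[
P=a(t)\big(\lambda(t)-X\cdot\nu\big)^+-b(t)\big(X\cdot\nu-\lambda(t)\big)^+,\qquad\chi^P=\one_{\{X\cdot\nu<\lambda(t)\}},\qquad\lambda'=a-b.
\]
Here $|\nu|=1$, the functions $a,b>0$ are measurable, and $a+b$ is bounded away from $0$ and $\infty$. We write $P_\sigma$ when $\lambda$ is replaced by $\lambda+\sigma$. A solution is \emph{trapped} between $P_\sigma$ and $P_{\sigma'}$ if $P_\sigma\le U\le P_{\sigma'}$ and $\chi^{P_\sigma}\le\chi\le\chi^{P_{\sigma'}}$.

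We call $P$ \emph{normalized} if $\nu=e_d$, $\lambda(0)=0$ and $a+b=1$. The last condition can be arranged by a change of time. Put $Q_r=B_r\times[-r/8,0]$. No constant below depends on the ratio $a/b$ or on the regularity of $a$ and $b$.

\subsection{Decay of oscillation}

\begin{lemma}\label{lem:harnack}
There are universal $\theta,\bar\ep>0$ with the following property. Let $P$ be normalized and $\ep\le\bar\ep$. If a solution is trapped between $P_{-\ep}$ and $P_\ep$ in $Q_1$, then in $Q_\theta$ it is trapped between $P_{-\ep}$ and $P_{(1-\theta)\ep}$, or between $P_{-(1-\theta)\ep}$ and $P_\ep$.
\end{lemma}

\begin{proof}
Write the values of $P_\ep-U$ at $-e_d/2$ and $e_d/2$ as $\ep ag^+$ and $\ep bg^-$. Then $g^\pm(t)\in[0,2]$. Put $g=ag^++bg^-$. The same construction for $U-P_{-\ep}$ gives $2-g$. By symmetry we may assume that $g$ has mean at least $1$ on $[-\frac18,-\frac1{16}]$.

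Let $D=\{|x|<\frac12,\ |y|<\frac12\}$. By the Harnack inequality, $P_\ep-U$ is at least $c_0\ep ag^+$ on the bottom of $D$ and at least $c_0\ep bg^-$ on the top. Fix a smooth $\eta(x)\in[0,1]$ that equals $1$ for $|x|\le\frac14$ and is positive exactly for $|x|<\frac13$. For a Lipschitz function $m(t)\in[0,1]$, set
\[
\phi=\lambda+\ep-\ep m\eta,\qquad D^\pm(t)=D\cap\{\pm(\phi-y)>0\}.
\]
Let $h_1^\pm$ and $h_2^\pm$ be harmonic in $D^\pm(t)$. Their boundary values are $h_1^\pm=\eta$ on the graph of $\phi$, $h_2^\pm=\eta$ on the horizontal face, and zero elsewhere. Define $\xi=\one_{\{y<\phi\}}$ and
\[
V=\begin{cases}a\,(\lambda+\ep-y-\ep mh_1^+-c_0\ep g^+h_2^+)&\text{in }D^+,\\
b\,(\lambda+\ep-y-\ep mh_1^--c_0\ep g^-h_2^-)&\text{in }D^-.\end{cases}
\]
Then $V=0$ on the graph, $\pm V>0$ in $D^\pm$, and $V\ge U$ on $\partial D$.

Let $H_i^\pm=\mp\partial_yh_i^\pm$, evaluated on the graph. The jump of $\partial_yV$ across the graph is
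\[
J=a-b-\ep m(aH_1^++bH_1^-)-c_0\ep(ag^+H_2^++bg^-H_2^-).
\]
The right side of \eqref{eq:renorm} for $V$ equals $S(0)\Delta V$. So $(V,\xi)$ is a supersolution provided that
\begin{equation}\label{eq:super}
\partial_t\phi=a-b-\ep m'\eta\ge J(1+|\nabla\phi|^2).
\end{equation}
For $|x|\ge\frac13$ this holds because $\eta=0$, $\nabla\phi=0$ and $H_i^\pm\ge0$. For $|x|\le\frac13$, Schauder estimates and Hopf's lemma give universal $c_1,\eta_0,C_1>0$ such that
\[
c_0H_2^\pm\ge c_1,\qquad|H_i^\pm|\le C_1,\qquad H_1^\pm\ge c_1\text{ where }\eta\le\eta_0.
\]
Also $|\nabla\phi|^2\le C\ep^2m$. Thus \eqref{eq:super} follows from
\[
m'\eta+C\ep m\le c_1g+m\min\{H_1^+,H_1^-\}.
\]
This holds if $m'=c_1g-Mm$ and $m(-\frac18)=0$, with $M$ large and $\ep$ small: consider $\eta\le\eta_0$ and $\eta>\eta_0$ separately. With this choice $0\le m\le1$, and $m\ge c_2>0$ on $[-\frac1{16},0]$.

Corollary \ref{cor:basic}(i) gives $U\le V$ and $\chi\le\xi$. For small $\theta$ and $\ep$ we have $h_1^\pm\ge\frac12$ in $Q_\theta$, so there $(V,\xi)$ lies below $P_{(1-c_2/2)\ep}$.
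\end{proof}

\subsection{Linearization}

\begin{lemma}\label{lem:improve}
There are universal $\varrho,\ep_0,C>0$ with the following property. Let $P$ be normalized, and let a solution with $0\in\Gamma_0$ be trapped between $P_{\pm\ep}$ in $Q_1$, where $\ep\le\ep_0$. Then it is trapped between $\tilde P_{\pm\varrho\ep/2}$ in $B_\varrho\times[-\varrho/4,0]$, for a planar solution $\tilde P$ with
\[
\tilde\lambda(0)=0,\qquad|\tilde\nu-e_d|+|\tilde a/a-1|+|\tilde b/b-1|\le C\ep.
\]
\end{lemma}

\begin{proof}
Consider a sequence of such solutions with $\ep_k\to0$. It suffices to prove the conclusion along a subsequence, with universal $\varrho$ and $C$.

\emph{Step 1: compactness.} Iterate Lemma \ref{lem:harnack} around each point $(x_0,\lambda_k(t_0),t_0)$ with $|x_0|\le\frac12$ and $t_0\ge-\frac1{16}$, down to scale $C\ep_k$. By the Arzel\`a--Ascoli argument there are a H\"older continuous $f$, with $|f|\le1$ and $f(0,0)=0$, and a universal $\vartheta>0$ such that the following holds. In the translate of $Q_r$ to such a point, $r\le\frac14$, the $k$th solution is trapped between the shifts of the $k$th planar solution by
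\begin{equation}\label{eq:shifts}
\ep_k\big(f(x_0,t_0)\pm(Cr^\vartheta+o(1))\big).
\end{equation}
For $z>\ep_k$ define $v_k^\pm(x,z,t)$ by
\[
U_k(x,\lambda_k-z,t)=a_k(z+\ep_kv_k^+),\qquad U_k(x,\lambda_k+z,t)=b_k(-z+\ep_kv_k^-).
\]
These functions are harmonic in $(x,z)$ and bounded by $1$, and $|v_k^\pm-f|\le Cz^\vartheta+o(1)$. Let $u$ be a weak-$*$ limit of $a_kv_k^++b_kv_k^-$. It is harmonic for $z>0$. Since $a_k+b_k=1$, it equals $f$ on $z=0$.

\emph{Step 2: the limit equation.} Subtract the equations for the $k$th solution and the $k$th planar solution. Test the difference with $\ep_k^{-1}\zeta(x,y-\lambda_k(t),t)$, where $\zeta$ is even in its second variable. The term containing $\lambda_k'$ is $O(\ep_k)$, and in the limit
\[
-\iint f\,\partial_t\zeta(x,0,t)=\iint_{z>0}u\,\Delta\zeta.
\]
Thus $\partial_tf=\partial_zu$ on $z=0$, weakly.

Mollify in $(x,t)$ and multiply by $\eta^4u$, where $\eta$ is a cutoff. After using the trace inequality to absorb the term containing $\partial_t\eta$, we get
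\[
\sup_t\int\eta^4f^2+\iint\eta^4|\nabla u|^2\le C\iint_{\operatorname{supp}\eta}u^2.
\]
Apply this successively to the $x$-derivatives of $u$. Then use elliptic boundary estimates at fixed times, and the equation. We find that all $x$-derivatives of $f$ and $\partial_tf$ are universally bounded for $|x|\le\frac14$ and $t\ge-\frac1{32}$.

\emph{Step 3: the new planar solution.} For fixed $t$, let $\hat v_k^\pm$ be harmonic in $B_{1/4}\cap\{z>0\}$, equal to $f$ on the flat part of the boundary and to $v_k^\pm(x,z+\ep_k,t)$ on the curved part. By the maximum principle and boundary estimates, $\hat v_k^\pm-v_k^\pm\to0$ uniformly in $B_{1/8}\cap\{z>\ep_k\}$. The functions $q_k^\pm(t)=\partial_z\hat v_k^\pm(0,0,t)$ are universally bounded, and
\begin{equation}\label{eq:taylor}
v_k^\pm=f+q_k^\pm z+O(|x|^2+z^2)+o(1).
\end{equation}
The bounded harmonic functions $a_k\hat v_k^++b_k\hat v_k^--u$ vanish on $z=0$ and tend weakly to zero. Hence $a_kq_k^++b_kq_k^-\rightharpoonup\partial_tf(0,\cdot)$. Set
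\[
\tilde a=a_k(1+\ep_kq_k^+),\qquad\tilde b=b_k(1-\ep_kq_k^-),\qquad\tilde\nu=\frac{(-\ep_k\nabla f(0,0),1)}{|(-\ep_k\nabla f(0,0),1)|}.
\]
Then $\tilde\lambda(t)=\int_0^t(\tilde a-\tilde b)=\lambda_k(t)+\ep_kf(0,t)+o(\ep_k)$. So in $B_\varrho\times[-\varrho/4,0]$,
\[
\tilde\lambda-X\cdot\tilde\nu=\lambda_k-y+\ep_k\big(f(x,t)+O(\varrho^2)+o(1)\big).
\]
Use \eqref{eq:taylor} where $|y-\lambda_k|\ge\sqrt{\ep_k}$, and \eqref{eq:shifts} elsewhere. The solution is trapped between the shifts of $\tilde P$ by $\pm\ep_k(C\varrho^2+o(1))$. Choose $\varrho$ with $C\varrho\le\frac14$.
\end{proof}

\begin{proposition}\label{prop:HS}
There are universal $\alpha_0\in(0,1)$ and $\ep_1>0$ with the following property. Let $P$ be normalized, and let a solution $(V,\xi)$ be trapped between $P_{\pm\ep}$ in $Q_1$, where $\ep\le\ep_1$. Then $\xi=\one_{\{y<f(x,t)\}}$ in $Q_{1/4}$, and there
\begin{gather}
|f-\lambda|+|\nabla f|+[\nabla f]_{C^{\alpha_0}_{x,t}}\le C\ep,\qquad\tfrac12a-2b\le\partial_tf\le2a-\tfrac12b,\label{eq:HS1}\\
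V^+\ge\tfrac12a(f-y)^+,\qquad V^-\ge\tfrac12b(y-f)^+.\label{eq:HS2}
\end{gather}
\end{proposition}

\begin{proof}
Iterate Lemma \ref{lem:improve} at a free boundary point $(X_0,t_0)\in Q_{1/2}$, normalizing time at each step. The accumulated change of time has derivative $1+O(\ep)$. We obtain a unit vector $\nu(X_0,t_0)=e_d+O(\ep)$ and, for each $r\le\frac14$, a planar solution $P^r$ whose front passes through $(X_0,t_0)$. Its slopes are $(1+O(\ep))a$ and $(1+O(\ep))b$, and its normal is $\nu(X_0,t_0)+O(\ep r^{\alpha_0})$. Its shifts by $\pm C\ep r^{1+\alpha_0}$ trap the solution in $(X_0,t_0)+Q_r$.

This gives the graph property. Comparing the planar solutions at two nearby points gives the H\"older bound on $\nabla f$. Taking $r$ comparable to $|y-f|$ gives \eqref{eq:HS2}. Finally, $P^r$ shows that the bounds on $\partial_tf$ hold after integration over $[t_0-r/8,t_0]$, with an error $O(r^{1+\alpha_0})$. The error disappears when we sum over a fine partition in time.
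\end{proof}

\section{Proof of Theorem \ref{thm:flat}}\label{sec:flat}

We return to the general case. Proposition \ref{prop:HS} needs information at every instant, and a flat interface does not provide it. We will average $U$ over short bursts of activity and use the averages as boundary data for a Hele-Shaw flow, to which the proposition applies. The specific heat enters only as an error. Fix
\[
N_1=\lceil3/\alpha_0\rceil,\qquad N_2=4(d+3)(N_1+3),\qquad N_3=2N_2+2.
\]

\begin{definition}\label{def:flat}
A sharp solution is \emph{$\delta$-flat at $(X_0,t_0)$, at scale $r$, in the direction $\nu$}, if $X_0\in\Gamma_{t_0}$ and there are $s_0<t_0$ and $\lambda:[s_0,t_0]\to[-\frac r8,\frac r8]$ such that, in $B_{2r}(X_0)\times[s_0,t_0]$:
\begin{enumerate}[(F1)]
\item $\chi_t=1$ where $(X-X_0)\cdot\nu<\lambda(t)-\delta r$, and $\chi_t=0$ where $(X-X_0)\cdot\nu>\lambda(t)+\delta r$;
\item $\A(X_0,r;s_0,t_0)\ge\delta^{1/4}$ and $\A(X_0,2r;s_0,t_0)\le\delta^{-3N_1}$;
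\item $|\beta(U)|\le\delta^{N_3}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
There is a universal $\delta_0>0$ with the following property. Let a solution be $\delta$-flat at $(0,t_0)$, at scale $1$, in the direction $e_d$, where $\delta\le\delta_0$. Then it is $\delta^{1+1/(2N_3)}$-flat at $(0,t_0)$ at scale $\delta^{N_1}$, in a direction $\nu'$ with $|\nu'-e_d|\le C\sqrt\delta$. Moreover,
\begin{equation}\label{eq:annulus}
\chi_{t_0}=\one_{\{y<0\}}\qquad\text{on }\{\delta^{N_1}\le|X|\le1,\ |y|>C\sqrt\delta\,|X|\}.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
R=\sqrt\delta,\qquad\rho=\delta^{N_1},\qquad\sigma=\delta^3\rho,\qquad\tau=\delta^{N_2}=\sigma^{4(d+3)},\qquad\gamma=\delta^{N_3}=\delta^2\tau^2.
\]
Since $0\in\Gamma_{t_0}$, we have $|\lambda(t_0)|\le\delta$.

\emph{Step 1: short windows.} Going backward from $t_0$, cut $[s_0,t_0]$ into intervals $I_j=[t_j,t_{j-1}]$ with $\A(0,1;t_j,t_{j-1})=\tau$, and discard the remainder. Let $\lambda_j=\lambda(t_j)$. Apply Lemma \ref{lem:clear}(a), for each phase, in the balls of radius $\delta/2$ centered at $(\lambda_j\pm\frac32\delta)e_d$. This shows that $|\lambda-\lambda_j|\le3\delta$ on $I_j$. Set
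\[
u_j^\pm=W^\pm_{t_j,t_{j-1}}+\tau^2(\lambda_j-y)^\pm.
\]
Then $u_j^\pm(\mp e_d/2)\ge\tau^2/4$. By \eqref{eq:w}, \eqref{eq:W} and (F2), Lemma \ref{lem:static} applies to $u_j^+$ and to the reflection of $u_j^-$, with $4\delta$ in place of $\delta$ and $k=3N_1+2N_2+1$. It gives $A_j^\pm>0$ with
\begin{equation}\label{eq:window}
|u_j^\pm-A_j^\pm(\lambda_j-y)^\pm|\le CA_j^\pm\big(\delta+|X-\lambda_je_d|^2\big)\quad\text{in }B_1.
\end{equation}
The numbers $A_j^\pm$ are comparable to $\fint_{B_1}u_j^\pm$, so $c\tau\le A_j^++A_j^-\le C\tau$.

On $I_j$ define
\[
a=A_j^+/|I_j|,\qquad b=A_j^-/|I_j|,\qquad g=(u_j^+-u_j^-)/|I_j|.
\]
Let $P$ be the planar solution with these slopes, normal $e_d$, and front $\ell(t)=-\int_t^{t_0}(a-b)$. Call $\int_t^{t_0}(a+b)$ the \emph{age} of $t$. By (F2), ages up to $c\delta^{1/4}$ occur. Let $s_1$ be the latest $t_j$ whose age is at least $R/8$. Then $[s_1,t_0]$ consists of at most $CR/\tau$ windows, and $|\ell|\le R/4$ on it. By \eqref{eq:sup},
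\begin{equation}\label{eq:supone}
\int_{s_1}^{t_0}\sup_{B_{1/2}}|U|\le C.
\end{equation}

\emph{Step 2: the front follows $\ell$.} We claim that $|\lambda-\ell|\le C\delta$ on $[s_1,t_0]$. Suppose that $t_j\ge s_1$ and $|\lambda|\le R$ on $[t_j,t_0]$. Summing \eqref{eq:window} gives
\[
\Big|w_{t_j,t_0}-\sum_{i\le j}\big(A_i^+(\lambda_i-y)^+-A_i^-(\lambda_i-y)^-\big)\Big|\le CR\delta\qquad\text{in }B_{4R}.
\]
Test \eqref{eq:w} with a cutoff $\zeta_1(x/R)\zeta_2(y/R)$ supported in $B_{4R}$, where $\zeta_2=1$ on $[-2,2]$ and $\int\zeta_1=1$. After division by $R^{d-1}$ we get
\[
\lambda(t_0)-\lambda_j=\sum_{i\le j}(A_i^+-A_i^-)+O(\delta).
\]
So $|\lambda_j-\ell(t_j)|\le C\delta$. Since $\lambda$ varies by at most $6\delta$ on the next window, the claim follows by induction on $j$.

Recall that $u_j^\pm$ vanishes where $\pm(y-\lambda_j)>4\delta$. Together with the claim and \eqref{eq:window}, this gives $P_{-C\delta}\le g\le P_{C\delta}$ in $B_{2R}\times[s_1,t_0]$.

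Let $(V,\xi)$ be the Hele-Shaw solution in $B_R\times[s_1,t_0]$ given by Lemma \ref{lem:exist}, with boundary values $g$ and $\xi_{s_1}=\chi_{s_1}$. By Corollary \ref{cor:basic}(i), it is trapped between $P_{\pm C\delta}$. Normalize time and rescale by $R$. Then Proposition \ref{prop:HS} applies with $\ep=C\sqrt\delta$. Let $s_2$ be the time of age $R/32$. In the original variables, on $B_{R/4}\times[s_2,t_0]$,
\[
\xi=\one_{\{y<f\}},\qquad|f-\lambda|\le C\delta,\qquad|\nabla f|\le C\sqrt\delta.
\]
The bounds \eqref{eq:HS2} and the bounds on $\partial_tf$ in \eqref{eq:HS1} hold there. The $C^{\alpha_0}$ seminorm of $\nabla f$ with respect to space and age is at most $C$.

\emph{Step 3: the two solutions are close.} Let $\phi_t=\int_{s_1}^t(V-U)$. Let $\psi_t\in H_0^1(B_R)$ solve
\[
\Delta\psi_t=\Delta\phi_t=\xi_t-\chi_t-\beta(U_t)+\beta(U_{s_1}).
\]
Multiply by $\partial_t\phi=V-U$ and use $(\xi-\chi)(V-U)\ge0$. This gives
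\begin{equation}\label{eq:Hminus}
\frac12\frac d{dt}\int_{B_R}|\nabla\psi|^2\le\int_{\partial B_R}\partial_n\psi\,(g-U)+2\gamma\int_{B_R}|V-U|.
\end{equation}
On each window we have, pointwise in space,
\[
\int_{I_j}(|U|+|V|+|g|)\le C\tau,\qquad\Big|\int_{I_j}(g-U)\Big|\le C\tau^2.
\]
For $t\in I_j$, the maximum principle gives $|\psi_t-\psi_{t_j}|\le C\tau$. This difference has bounded Laplacian and vanishes on $\partial B_R$. A quadratic barrier in a slab of width $\sqrt\tau$ along a tangent plane gives $|\partial_n(\psi_t-\psi_{t_j})|\le C\sqrt\tau$. Also $|\partial_n\psi|\le C$.

Consequently the boundary term in \eqref{eq:Hminus} contributes at most $C\tau^{3/2}$ over a full window, and at most $C\tau$ over part of one. Summing, $\int|\nabla\psi_t|^2\le C\sqrt\tau$. The harmonic function $\phi_t-\psi_t$ has boundary values $O(\tau)$. Therefore
\begin{equation}\label{eq:close}
\|\phi_t\|_{L^2(B_R)}+\|\xi_t-\chi_t\|_{H^{-1}(B_R)}\le C\tau^{1/4}=C\sigma^{d+3}\qquad\text{for }t\in[s_1,t_0].
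\end{equation}

\emph{Step 4: clearing.} Let $s_3$ be the time of age $\rho/32$. We claim that
\begin{equation}\label{eq:agree}
\chi_t=\xi_t\quad\text{on }B_{R/8}\cap\{|y-f(x,t)|>8\sigma\},\qquad t\in[s_3,t_0].
\end{equation}
By symmetry it is enough to consider a point $Y=(x,y)$ of this set with $y>f(x,t)+8\sigma$. Let $s$ be the smallest time in $[s_2,t]$ such that $y-f(x,\cdot)\ge4\sigma$ on $[s,t]$. Then $\xi=0$ in $B_{2\sigma}(Y)\times[s,t]$. By \eqref{eq:close}, $\fint_{B_\sigma(Y)}\chi_{t'}\le C\sigma^3$ for all $t'\in[s,t]$. Since $U^+=U^+\chi$, \eqref{eq:supone} then gives $\fint_{B_\sigma(Y)}W^+_{s,t}\le C\sigma^3$.

Suppose first that $\int_s^tb\ge\sigma$. By \eqref{eq:HS2}, $\int_s^tV\le-\sigma^2$ in $B_{\sigma/4}(Y)$. By \eqref{eq:close}, Lemma \ref{lem:clear}(b) applies.

Suppose instead that $\int_s^tb<\sigma$. The lower bound on $\partial_tf$ gives
\[
y-f(x,s)\ge6\sigma+\tfrac12\int_s^ta.
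\]
This forces $s=s_2$, and then $y-f(x,s_2)\ge R/100$. By (F1), $\chi_{s_2}=0$ in $B_\sigma(Y)$, so Lemma \ref{lem:clear}(a) applies.

In both cases $\chi_t=0$ near $Y$, which proves \eqref{eq:agree}.

\emph{Step 5: conclusion.} Since $0\in\Gamma_{t_0}$, \eqref{eq:agree} gives $|f(0,t_0)|\le8\sigma$. Now \eqref{eq:annulus} follows from (F1) for $|X|\ge R/8$, and from \eqref{eq:agree} for $|X|<R/8$.

We check Definition \ref{def:flat} at scale $\rho$ on $[s_3,t_0]$. For $|x|\le2\rho$,
\[
|f(x,t)-f(0,t)-\nabla f(0,t_0)\cdot x|\le C\rho^{1+\alpha_0}\le C\delta^3\rho,\qquad|f(0,t)|\le8\sigma+\rho/16.
\]
So (F1) holds with $\delta^2$ in place of $\delta$, and with $\nu'$ normal to the graph at $(0,t_0)$.

By \eqref{eq:HS2}, $\int_{s_3}^{t_0}V$ is at least $c\rho\int_{s_3}^{t_0}a$ on $B_\rho\cap\{y<-\rho/2\}$, and at most $-c\rho\int_{s_3}^{t_0}b$ on $B_\rho\cap\{y>\rho/2\}$. With \eqref{eq:close}, this gives $\A(0,\rho;s_3,t_0)\ge c$. By \eqref{eq:supone}, $\A(0,2\rho;s_3,t_0)\le C\rho^{-2}$. This proves (F2).

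Condition (F3) matters only in the Stefan case. There $|I_j|\ge c\tau/\gamma\ge1$. So for $t\in[s_3,t_0]$, Step 2 gives $|\lambda|\le C\delta$ on $[t-1,t]$. In $B_1\times[t-1,t]$ the function $U^\pm$ is subcaloric, is bounded by $C\gamma$, and vanishes for $\pm y\ge C\delta$. Comparison with a caloric function in a half-cylinder gives $|U_t|\le C\delta\gamma$ in $B_{2\rho}$. Since $C\delta\gamma\le\delta^{N_3+1/2}$, the proof is complete.
\end{proof}

\begin{proposition}\label{prop:pointwise}
Let $\alpha=1/(2N_1(2N_3+1))$ and $\delta\le\delta_0$.
\begin{enumerate}[(i)]
\item If a solution is $\delta$-flat at $(X_0,t_0)$ at scale $r$, there is a unit vector $\nu$ such that
\[
\chi_{t_0}(X_0+X)=\one_{\{X\cdot\nu<0\}}\qquad\text{for a.e. }X\in B_r\text{ with }|X\cdot\nu|>Cr^{-\alpha}|X|^{1+\alpha}.
\]
\item Suppose the solution is $\delta$-flat, at one fixed scale $r$, at every $(X,t)$ near $(X_0,t_0)$ with $X\in\Gamma_t$. Then $(X_0,t_0)$ is regular.
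\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $r=1$ and iterate Lemma \ref{lem:step}, starting from $\delta_1=\delta$ and $r_1=1$. We obtain $\delta_{k+1}=\delta_k^{1+1/(2N_3)}$ and $r_{k+1}=\delta_k^{N_1}r_k$, and directions $\nu_k\to\nu$ with $|\nu_k-\nu|\le C\sqrt{\delta_k}$. Summing the exponents gives $r_{k+1}\ge\delta_k^{N_1(2N_3+1)}$, that is, $\sqrt{\delta_k}\le r_{k+1}^\alpha$. Apply \eqref{eq:annulus} on each annulus $r_{k+1}\le|X|\le r_k$.

(ii) If no such points accumulate at $(X_0,t_0)$, then $\chi$ is constant nearby, by weak continuity in time. Otherwise, weak continuity shows that the conclusion of (i) holds at $(X_0,t_0)$ as well. It also shows that $\Gamma_t$ passes near $X_0$ for all $t$ near $t_0$, and that $\nu(X,t)\to\nu(X_0,t_0)$. So (i) represents $\chi_t$ near $X_0$ as the indicator of a subgraph over a fixed hyperplane, with uniformly bounded $C^{1,\alpha}$ norm. Weak continuity and this bound give continuity in $t$.
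\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
The solution is sharp by Corollary \ref{cor:basic}(ii). If $\delta$ is small in terms of $\Lambda$, it is $\delta^{1/N_3}$-flat at scale $1$ at every $(X,t)$ with $X\in\Gamma_t\cap B_{1/2}$ and $t$ close to $T$. Apply Proposition \ref{prop:pointwise}(ii).
\end{proof}

\section{Small Dissipation Implies Flatness}\label{sec:diss}

For a solution and $h\in\R^d$, put $E_h=\chi(1-\chi^h)+(\beta(U)-\beta(U^h))^+$ and
\begin{equation}\label{eq:D}
\D_h^{s,t}=\Delta\int_s^t(U-U^h)^+-E_h(t)+E_h(s).
\end{equation}
By Lemma \ref{lem:kato}, this is a nonnegative measure on $\Omega\cap(\Omega-h)$. It is additive in the time interval. The following $\ep$-regularity criterion is the core of the paper.

\begin{theorem}\label{thm:eps}
There are universal $K\ge1$ and $\delta_*\in(0,\delta_0]$ with the following property. Let $(U,\chi)$ be a sharp solution in $B_{3Kr}(X_0)\times[s_0,t_0]$ with $X_0\in\Gamma_{t_0}$, $|\beta(U)|\le1/K$, and
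\[
\int_{B_{Kr}}\D_h^{s_0,t_0}(B_{Kr}(X_0))\,dh\le r^{2d}/K.
\]
Assume one of the following:
\begin{enumerate}[(A)]
\item $\A(X_0,r;s_0,t_0)=2$;
\item $\A(X_0,r;s_0,t_0)\le2$, and $\chi_{s_0}$ is constant in $B_{Kr}(X_0)$.
\end{enumerate}
Then the solution is $\delta_*$-flat at $(X_0,t_0)$ at scale $r$.
\end{theorem}

The proof occupies the rest of this section, and $\delta_*$ is chosen at its end. Normalize $X_0=0$, $r=1$ and $s_0=0$. Let $(U_k,\chi_k)$ satisfy the hypotheses with $K=k$ on $[0,T_k]$. We must show that infinitely many of these solutions are $\delta_*$-flat. We pass to subsequences freely, and we assume that all of them satisfy the same alternative, (A) or (B).

\subsection{Compactness}
The hypotheses bound $U_k$ only in $B_1$. Small dissipation extends the bound to every ball.

\begin{lemma}\label{lem:doubling}
For each $R\ge1$ there is $C_R$ such that $\int_0^{T_k}\sup_{B_R}|U_k|\le C_R$ for all large $k$.
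\end{lemma}

\begin{proof}
We drop the index $k$. Let $|h|\le\frac12$, and let $Z$ be either of the functions $\int_0^T(U-U^h)^\pm$. By \eqref{eq:D} and \eqref{eq:w}, $\Delta Z$ differs from $\D_h^{0,T}$ by a bounded function. In $B_{2R}$, write $Z$ as a harmonic function plus a Green potential. The harmonic part is nonnegative because $Z$ is. The potential has $L^1$ norm at most $C_R|\Delta Z|(B_{2R})$. By the Harnack inequality,
\[
\int_{B_R}Z\le C_R\Big(\int_{B_{1/2}}Z+\D_h^{0,T}(B_{2R})+1\Big).
\]
Here $\int_{B_{1/2}}Z\le C\A(0,1;0,T)\le C$. Integrating in $h$ gives
\[
\int_{B_{1/2}}\int_0^T\int_{B_R}|U-U^h|\,dX\,dt\,dh\le C_R.
\]
If $R\ge1$ and $X\in B_{R+1/8}$, a fixed fraction of the vectors $h\in B_{1/2}$ satisfy $X+h\in B_R$. So a bound for $\int_0^T\int_{B_R}|U|$ yields one for $B_{R+1/8}$. Start from $R=1$, and finish with \eqref{eq:sup}.
\end{proof}

Choose $j_k\to\infty$ slowly. As a new time variable take
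\[
\frac t{T_k}+\sum_{j\le j_k}2^{-j}C_j^{-1}\int_0^t\sup_{B_j}|U_k|,
\]
multiplied by a constant so that its range is $[0,1]$. Divide $U_k$ by the derivative of the new variable. Then $U_k$ is locally bounded, uniformly in $k$. The time integrals of $U_k^\pm$ and $(U_k-U_k^h)^+$ are unchanged. So \eqref{eq:w}, \eqref{eq:W}, \eqref{eq:D} and Lemma \ref{lem:clear} remain available, with the terms involving $\beta$ keeping their old values, which are $O(1/k)$.

By \eqref{eq:w}, we may assume that $\chi_k(t)\rightharpoonup p_t$ for every $t\in[0,1]$. We may also assume that
\[
U_k^\pm\rightharpoonup u^\pm,\qquad(U_k(X,t)-U_k(Y,t))^+\rightharpoonup z(X,Y,t),
\]
weakly-$*$ on bounded sets. Put $u=u^+-u^-$ and $q=1-p$. Then $\partial_tp=\Delta u$, the functions $u^\pm$ are subharmonic for a.e.\ $t$, and
\begin{equation}\label{eq:zbounds}
(u(X)-u(Y))^+\le z(X,Y)\le u^+(X)+u^-(Y).
\end{equation}
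As functions of $(X,Y)$, the products $\chi_k(X)(1-\chi_k(Y))$ converge weakly to $p(X)q(Y)$. The dissipation tends to zero. Hence, for a.e.\ $t$, in the sense of distributions on $\R^{2d}$,
\begin{equation}\label{eq:zero}
(\nabla_X+\nabla_Y)^2z=\partial_t\big(p(X)q(Y)\big)=\Delta u(X)\,q(Y)-p(X)\,\Delta u(Y).
\end{equation}

\begin{lemma}\label{lem:open}
The following hold for a.e.\ $t$, also after the exchange of phases.
\begin{enumerate}[(i)]
\item $u^+q=0$.
\item $u$ is harmonic in every open set in which $p_t=1$.
\item Almost every point of $\{u^+>0\}$ has a neighborhood in which $p_t=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\varphi\ge0$ be a cutoff. Let $W_k$ and $\bar\chi_k$ be as in \eqref{eq:barchi}, for an interval $[s,t]$. Locally $W_k\le C(t-s)$, so \eqref{eq:barchi} gives
\[
\int\varphi\,W_k(1-\chi_k(s))\le C(t-s)\int\varphi\,(\bar\chi_k-\chi_k(s))\le C(t-s)(t-s+1/k).
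\]
The $W_k$ are locally bounded with $\Delta W_k\ge-1/k$, so they converge strongly in $L^1_{\rm loc}$. Hence $\int\varphi q_s\int_s^tu^+\le C(t-s)^2$. Divide by $t-s$ and let $t\downarrow s$.

(ii) Take $t$ at which $\frac d{dt}\int\varphi p_t=\int u\Delta\varphi$ for all test functions $\varphi$. If $\varphi\ge0$ is supported where $p_t=1$, then $\int\varphi p$ is maximal at time $t$, so the derivative is zero.

(iii) Let $(X,t)$ be a Lebesgue point of $u^\pm$ and $q$ with respect to parabolic cylinders, at which $u^+=m>0$ and $u^-=q=0$. For small $r$ there is $s\in(t-2r^2/m,\,t-r^2/m)$ with
\[
\fint_{B_r(X)}q_s<\kappa,\qquad\int_s^t\fint_{B_r(X)}u^-<\kappa r^2,\qquad\int_s^t\fint_{B_{r/4}(X)}u^+>\frac{r^2}2.
\]
Lemma \ref{lem:clear}(b), with the phases exchanged, gives $\chi_k(t)=1$ in $B_{r/8}(X)$ for large $k$.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem:rigid}
For a.e.\ $t$, either $u(\cdot,t)$ is constant, or
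\[
u=a(\lambda-X\cdot\nu)^+-b(X\cdot\nu-\lambda)^+\qquad\text{and}\qquad p_t=\one_{\{X\cdot\nu<\lambda\}}
\]
for some unit vector $\nu$, some $\lambda\in\R$, and $a,b\ge0$.
\end{lemma}

\begin{proof}
Fix a time at which \eqref{eq:zbounds}, \eqref{eq:zero} and Lemma \ref{lem:open} hold. Exchanging phases if necessary, assume $u^+\not\equiv0$. Let $O$ be the open set of points near which $p=1$ and $u$ is positive and harmonic, and let $F=\R^d\setminus O$. Then $u^+=0$ a.e.\ on $F$. If $F$ is empty, $u$ is constant by Liouville's theorem, so assume it is not.

The set $F$ has positive measure in every ball that meets it. Indeed, if $F$ were null in a ball, then $p=1$ in that ball. So $u$ would be harmonic, and hence positive, throughout the ball.

Let $O_0$ be a component of $O$. The right side of \eqref{eq:zero} vanishes for $Y\in O_0$. So for a.e.\ $h$, the function $Y\mapsto z(Y+h,Y)$ is nonnegative and harmonic in $O_0$. By \eqref{eq:zbounds} it vanishes a.e.\ on $O_0\cap(F-h)$. This set has positive measure when $h\in F-O_0$, and then the function vanishes identically. By \eqref{eq:zbounds} and the continuity of translations,
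\begin{equation}\label{eq:mono}
u^+(Y+h)\le u(Y)\quad\text{for a.e. }Y\in O_0,\qquad\text{for every }h\in F-O_0.
\end{equation}

Take $X_1\in O_0$ and a nearest point $Y_1\in F$. Let $\nu$ be the direction of $Y_1-X_1$. The ball centered at $X_1$ with $Y_1$ on its boundary lies in $O_0$. So $F-O_0$ contains all small positive multiples of each vector $e$ with $e\cdot\nu>0$. By \eqref{eq:mono}, $\partial_eu\le0$ in all of $O_0$ for these $e$. Thus $\nabla u=-|\nabla u|\nu$ in $O_0$. Since $u$ is harmonic, $\nabla u=-a\nu$ in $O_0$ for a constant $a\ge0$.

Suppose $a=0$. Then \eqref{eq:mono} with $h=Y_1-X_1$ shows that, near $Y_1$, the subharmonic function $u^+$ is bounded by its constant value on $O_0$. By the strong maximum principle it equals this positive value near $Y_1$. This is impossible, because $F$ has positive measure there.

So $a>0$, and $\nu$ does not depend on $X_1$. Hence $\dist(\cdot,F)$ has gradient $-\nu$ a.e.\ in $O_0$, which means that $O_0=\{X\cdot\nu<\lambda\}$ for some $\lambda$. This applies to every component of $O$, so there are at most two. It follows that $F$ contains a slab adjacent to $O_0$. Locally bounded subharmonic functions belong to $H^1_{\rm loc}$, so $u=0$ on $\partial O_0$. Now $F-O_0$ contains every $h$ with $h\cdot\nu>0$, and \eqref{eq:mono} with $Y$ close to $\partial O_0$ excludes a second component. We conclude that $u^+=a(\lambda-X\cdot\nu)^+$.

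By the same argument, either $u^-=b(X\cdot\nu-\mu)^+$ with $b>0$ and $\mu\ge\lambda$, or $u^-\equiv0$, in which case we put $\mu=\infty$. If $\mu=\lambda$ we are done. Otherwise consider \eqref{eq:zero} for $\lambda<X\cdot\nu<\mu$ and $Y\cdot\nu<\mu$. There $z=0$ and $\Delta u(X)=0$, so $p(X)\Delta u(Y)=0$. Since $a>0$, this gives $p=0$ in the slab $\{\lambda<X\cdot\nu<\mu\}$. If $\mu$ were finite, the exchange of phases would give $p=1$ in the same slab. So $\mu=\infty$ and $p=\one_{\{X\cdot\nu<\lambda\}}$.
\end{proof}

Let $\mathcal S$ consist of the indicators of half-spaces and the constants $0$ and $1$. The set of times with $p_t\in\mathcal S$ is closed. It is not empty, since $p_0\in\mathcal S$ in case (B) and $u\not\equiv0$ in case (A). On a complementary interval $u=0$, so $p_t$ would not change there. Hence $p_t\in\mathcal S$ for all $t\in[0,1]$.

Consider an interval of times on which $p_t=\one_{\{X\cdot\nu(t)<\lambda(t)\}}$. Locally, $(\nu,\lambda)$ is a smooth function of finitely many moments $\int\varphi p_t$, so it is locally Lipschitz in $t$. The equation $\partial_tp=\Delta u$ then says that $\lambda'-X\cdot\nu'=a-b$ on the hyperplane. Therefore, on such an interval,
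\begin{equation}\label{eq:front}
\nu\text{ is constant}\qquad\text{and}\qquad\lambda'=a-b.
\end{equation}

\subsection{Returning to the sequence}
It remains to show that $\chi_k$ equals $p$ exactly, away from the limiting front. Let $\Pi_t$ be the open set whose indicator is $p_t$; it is a half-space, all of $\R^d$, or empty. Write $\A_\infty(s,t)=\int_s^t\fint_{B_1}|u|$ for the limit of the activities in $B_1$.

\begin{lemma}\label{lem:return}
Let $t\in(0,1]$. In case (A), assume that $\A_\infty(0,t)\ge1$ and that $\Pi_t$ meets $B_{1/8}$. Then for each $Y\in\Pi_t$ there is a relative neighborhood of $(Y,t)$ in which $\chi_k=1$ for all large $k$. The same holds with the phases exchanged.
\end{lemma}

\begin{proof}
Let $s_*$ be the infimum of the times $s$ such that $Y\in\Pi_{t'}$ for all $t'\in[s,t]$.

Suppose first that $u^+\not\equiv0$ on $\R^d\times(s_*,t)$. By Lemma \ref{lem:rigid}, there is $s\in(s_*,t)$ with $\int_s^tu^+(Y,\cdot)>0$. For small $r$, the ball $B_r(Y)$ lies in $\Pi_{t'}$ from time $s$ until slightly after $t$. If $r$ is small enough, Lemma \ref{lem:clear}(b) with the phases exchanged applies for large $k$ and all final times near $t$.

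Suppose next that $u^+\equiv0$ on $\R^d\times(s_*,t)$. Then $\partial_tp=-\Delta u^-\le0$ there, so $Y\in\Pi_{s_*}$. This forces $s_*=0$. In case (B) we get $\chi_k(0)=1$ in $B_k$ for large $k$, and Lemma \ref{lem:clear}(a) applies.

In case (A) this second situation cannot occur. The sets $\Pi_{t'}$, $t'\le t$, are nested, so $W=\int_0^tu^-$ is a function of one variable. It vanishes on $\Pi_t$ and satisfies $\Delta W=p_0-p_t\le1$. Thus $W\le\frac12(\frac98)^2<1$ in $B_1$, contrary to $\A_\infty(0,t)\ge1$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:eps}]
The origin lies on the free boundary of every $\chi_k(1)$. By Lemma \ref{lem:return}, it lies in neither open phase of $p_1$. So $\Pi_1$ is a half-space with $\lambda(1)=0$.

Let $t_1$ be the smallest time such that $\A_\infty(t_1,1)\le1$ and such that, for all $t\in[t_1,1]$, $\Pi_t$ is a half-space with $|\lambda(t)|\le\frac1{16}$. Then $t_1>0$, because $\A_\infty(0,1)=2$ in case (A) and $p_0$ is constant in case (B). So either $\A_\infty(t_1,1)=1$ or $|\lambda(t_1)|=\frac1{16}$.

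On $[t_1,1]$, the averages of $|u|$ over $B_1$ and over $B_2$ are both comparable to $a+b$. By \eqref{eq:front}, the limiting activities on $[t_1,1]$ in these two balls therefore lie between two positive dimensional constants. Choose $\delta_*\le\delta_0$ so small that these bounds imply (F2) with strict inequalities.

Lemma \ref{lem:return} applies to both phases at every $t\in[t_1,1]$. By compactness, (F1) holds on $[t_1,1]$ for large $k$. Condition (F3) holds as soon as $1/k\le\delta_*^{N_3}$. Hence $(U_k,\chi_k)$ is $\delta_*$-flat for large $k$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:slices}}\label{sec:proofs}

Let $(U,\chi)$ be as in Theorem \ref{thm:main}. By \eqref{eq:data}, $|\Gamma_0|=0$, so the solution is sharp. Fix a compact $\K\subset\Omega$ and $0\le\varphi\in C_c^\infty(\Omega)$ with $\varphi=1$ near $\K$. From now on, constants may depend on $\K$ and on the solution.

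Test \eqref{eq:D} with $\varphi$. By \eqref{eq:data} and the integrability of $\nabla U$, for small $h$ and all $t$,
\begin{equation}\label{eq:budget}
\int\varphi E_h(t)+\int\varphi\,d\D_h^{0,t}\le\int\varphi E_h(0)+\int_0^T\!\!\int|U-U^h||\Delta\varphi|\le C|h|.
\end{equation}
Both theorems follow from one covering.

\begin{proposition}\label{prop:cover}
For all small $r$, the set $\Sigma\cap(\K\times(0,T])$ is covered by at most $Cr^{1-d}$ cylinders $B_r(Z)\times[s,t]$ with $\A(Z,2r;s,t)\le2^{d+3}$.
\end{proposition}

\begin{proof}
We first check that the hypothesis on $\beta(U)$ in Theorem \ref{thm:eps} holds automatically at small scales. This concerns only the Stefan case. Let $X\in\Gamma_t$ be near $\K$, with $\A(X,4r;s,t)\le2$. Then $U(X,t)=0$. Suppose $|U|\ge\eta$ at some point of $B_{12Kr}(X)\times[s,t]$. By uniform continuity, for small $r$ we have $|U|\ge\eta/2$ on $B_{4r}(X)\times J$, where $J\subset[s,t]$ is an interval whose length depends only on $\eta$. This contradicts $\A\le2$ when $r$ is small. So $|\beta(U)|\le1/K$ on that cylinder for all small $r$, uniformly in $X$, $s$ and $t$.

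Cover $\K$ by the balls $B_r(Z)$ that meet it, with $Z\in(r/\sqrt d)\mathbb Z^d$. For each $Z$, divide $[0,T]$ into consecutive closed intervals $J_1,J_2,\dots$ on which the activity in $B_{2r}(Z)$ equals $2^{d+3}$; on the last interval it may be smaller. Let $J_m^*$ be the union of those of $J_{m-2},\dots,J_{m+1}$ that exist. Call the pair $(Z,m)$ \emph{bad} if
\[
\int_{B_{4Kr}}\D_h^{J_m^*}(B_{5Kr}(Z))\,dh>\frac{r^{2d}}K,\qquad\text{or if}\qquad m\le2\ \text{ and }\ \dist(Z,\Gamma_0)<5Kr.
\]
The sets $B_{5Kr}(Z)\times J_m^*$ have bounded overlap. By \eqref{eq:budget}, the integrals above add up to at most $Cr^{d+1}$. So there are at most $Cr^{1-d}$ bad pairs of the first kind. By \eqref{eq:data}, the same is true for the second kind.

Let $(Z,m)$ be a pair that is not bad, and let $(X_0,t_0)\in B_r(Z)\times J_m$ with $t_0>0$. Take $(X,t)$ close to $(X_0,t_0)$, with $X\in\Gamma_t$. Since $B_{4r}(X)\supset B_{2r}(Z)$, the activity in $B_{4r}(X)$ on a full interval $J_i$ is at least $2$.

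If there is $s\in J_m^*$ with $\A(X,4r;s,t)=2$, then Theorem \ref{thm:eps}(A) applies at scale $4r$. If not, then $m\le2$ and $\A(X,4r;0,t)<2$. In that case $\chi_0$ is constant in $B_{4Kr}(X)$, and Theorem \ref{thm:eps}(B) applies. By Proposition \ref{prop:pointwise}(ii), $(X_0,t_0)$ is regular. So the cylinders $B_r(Z)\times J_m$ of the bad pairs cover the singular set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:cover}, $\pi(\Sigma)\cap\K$ is covered by $Cr^{1-d}$ balls of radius $r$. This is (i). For (ii), apply \eqref{eq:budget} with $h$ and $-h$. It shows that the perimeter of $\{\chi_t=1\}$ near $\K$ is bounded independently of $t$. This bounds the measure of $\Gamma_t\setminus\Sigma_t$ in $\K$, and (i) bounds that of $\Sigma_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
It is enough to work over $\K$. We take $r$ dyadic, which does not change the notion of a critical point.

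(i) Let $\Sigma(\eta,r)$ be the set of singular points with $\A(X,r;t-r,t)>\eta$. Take points of this set in one cylinder of Proposition \ref{prop:cover}, at times separated by at least $r$. The intervals $(t-r,t)$ are disjoint, and all but one lie in the time interval of the cylinder. Each carries activity at least $2^{-d-2}\eta$ in $B_{2r}(Z)$. So there are at most $1+C/\eta$ such points.

Hence $\Sigma(\eta,r)$ is covered by $C_\eta r^{1-d}$ balls of radius $3r$ in $\R^{d+1}$. For $\ep>0$ the sum of $r^{1-d}r^{d-1+\ep}$ over dyadic $r\le1$ converges. So the points that belong to $\Sigma(\eta,r)$ for infinitely many $r$ form a set of dimension at most $d-1$. Every non-critical singular point belongs to one of these sets, with $\eta$ rational. The statement on time slices follows from the slicing inequality for Hausdorff measures.

(ii) Let $\Sigma'$ be the set of singular points that are not stagnant, and fix $\eta>0$. If $(X,t)\in\Sigma'$, then for all small $r$, any cylinder of Proposition \ref{prop:cover} that contains $(X,t)$ begins at a time in $[t-\eta,t]$. Let $n_r(t)$ be the number of cylinders that begin in this interval. Then
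\[
\Hd(\Sigma'_t\cap\K)\le C\liminf_{r\to0}r^{d-1}n_r(t),\qquad\int_0^Tr^{d-1}n_r(t)\,dt\le C\eta.
\]
Apply Fatou's lemma and let $\eta\to0$.
\end{proof}

\section{Commentary}\label{sec:commentary}

\subsection{Why translations of finite length?}
As $h\to0$, the average of $\D_h/|h|$ over directions formally becomes the dissipation of the total variation of $\chi+\beta(U)$. Inside the phases, its density is a multiple of
\[
\big(|D^2U|^2-|\nabla|\nabla U||^2\big)/|\nabla U|,
\]
whose numerator is the quantity of Sternberg and Zumbrun \cite{SZ}. This limit would not serve in Theorem \ref{thm:eps}. Two parallel fronts can approach each other without losing any perimeter, up to the instant when they touch. By contrast, the nonlocal perimeter $\fint_{B_r}\int|\chi-\chi^h|\,dX\,dh$ starts to drop as soon as they are within distance $r$.

\subsection{Regular points are classical}
Near a regular point of the free boundary, $f$ solves the graph equation
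\begin{equation}\label{eq:graph}
\partial_tf=\big(|\nabla U^+|-|\nabla U^-|\big)\sqrt{1+|\nabla f|^2}.
\end{equation}
In the Hele-Shaw case, $U^\pm$ are $C^{1,\alpha}$ up to the graph for a.e.\ $t$, by Schauder estimates. So \eqref{eq:weak} gives \eqref{eq:graph} in $L^2_tC_x^\alpha$. Invariance under changes of time shows that $\partial_tf$ need not be continuous; compare the planar examples in \cite{AS}.

In the Stefan case, let $\omega(r)$ be the supremum of $|U|$ within parabolic distance $Cr$ of the graph. Testing \eqref{eq:w} as in Step 2 of Lemma \ref{lem:step}, with $\zeta_1$ even, gives
\[
|f(x,t)-f(x,t')|\le C\big(r\omega(r)+r^{1+\alpha}\big)\qquad\text{for }|t-t'|\le r^2.
\]
So $f$ is Lipschitz for the parabolic distance, and boundary H\"older estimates give $\omega(r)\le Cr^{\alpha'}$ for some $\alpha'\in(0,\alpha]$. The same inequality now shows that $f$ is parabolically $C^{1,\alpha'}$. Then $\nabla U^\pm$ are H\"older continuous up to the graph \cite[Chapter IV]{Lie}, and by \eqref{eq:graph} so is $\partial_tf$.

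\subsection{Two examples}\label{sec:examples}
For $0\le t\le T$ let $\chi=\one_{\{|y|>T-t\}}$. Let $U=(|y|+t-T)^+$ in the Hele-Shaw case, and $U=c_+^{-1}(e^{c_+(|y|+t-T)}-1)^+$ in the Stefan case. Then $\Sigma=\{y=0,\ t=T\}$, and none of its points is critical. So the exponent $d-1$ is optimal in Theorems \ref{thm:main}(i) and \ref{thm:slices}(i).

The harmonic function $U=x_1y$, with $\chi=\one_{\{U>0\}}$, is a stationary solution in both cases. Here $\Sigma_t$ has dimension $d-2$ at every time, and $\Sigma$ has parabolic dimension $d$. So the one-phase bound of \cite{FRS2} on the parabolic dimension is false for two phases, and the set of singular times need not be small.

\subsection{Some questions}
\begin{itemize}
\item Theorem \ref{thm:slices}(i) leaves out the critical points. If $\Gamma_0$ is smooth, does all of $\Sigma_t$ have dimension at most $d-2$ for a.e.\ $t$?
\item Is $\pi(\Sigma)$ rectifiable, with $\Hd$-almost every point arising from a collision of flat fronts?
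\item Our proof uses the divergence structure of \eqref{eq:weak}. It does not cover the general balance laws $G$ or the unequal diffusion matrices of \cite{AS}. Is there a substitute for $\D_h$ in that setting?
\end{itemize}

\appendix
\section{Proofs of the background lemmas}

\begin{proof}[Proof of Lemma \ref{lem:kato}]
We first show that a solution satisfies \eqref{eq:renorm} with equality, for every bounded Lipschitz $S$. For constant $S$ this is \eqref{eq:weak}, so assume $S(0)=0$.

In the Stefan case $U$ is smooth where it is nonzero. So the identity holds if $S$ vanishes near $0$. In general, replace $S'$ by $S'\one_{\{|u|>\eta\}}$ and let $\eta\to0$.

In the Hele-Shaw case we may assume, by linearity and symmetry, that $S\ge0$ is supported in $[0,\infty)$. Let $\zeta=\varphi S(U)$ with a test function $\varphi\ge0$. On $\{\zeta>0\}$ we have $\chi=1$. So there the forward time difference quotients of $\chi$ are nonpositive, and the backward ones are nonnegative. Both converge to $\Delta U$ in $L^2_{\rm loc}H^{-1}_{\rm loc}$. Hence $\iint\nabla U\cdot\nabla\zeta=0$, which is the identity.

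For the inequality, regard $(U,\chi)$ as functions of $(X,t)$ and $(V,\xi)$ as functions of $(Y,s)$, and define $E$ in these doubled variables. Let $S_\ep$ be a smooth nondecreasing function equal to $0$ on $(-\infty,-\ep]$ and to $1$ on $[\ep,\infty)$. Using translates of $S_\ep$ in \eqref{eq:renorm} gives
\begin{equation}\label{eq:theta}
\partial_t\big(\beta(U)^++\theta\chi\big)\le\Delta U^+\qquad\text{for every }\theta\in[0,1].
\end{equation}
Where $V(Y,s)=0$, use \eqref{eq:theta} with $\theta=1-\xi(Y,s)$. Where $V(Y,s)\ne0$, use \eqref{eq:renorm} with $S=S_\ep(\cdot-V(Y,s))$, and note that $S(0)\to1-\xi(Y,s)$. Integrating in $(Y,s)$ gives
\[
\partial_tE\le\Delta_X(U-V)^+-\one_{\{V\ne0\}}S_\ep'(U-V)|\nabla U|^2+o(1),
\]
where $o(1)$ tends to zero in distributions as $\ep\to0$. The symmetric argument for the supersolution gives
\[
\partial_sE\le\Delta_Y(U-V)^+-\one_{\{U\ne0\}}S_\ep'(U-V)|\nabla V|^2+o(1).
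\]
By the chain rule,
\[
0=2\nabla_X\cdot\nabla_Y(U-V)^++2S_\ep'(U-V)\nabla U\cdot\nabla V+o(1).
\]
Gradients vanish a.e.\ on zero sets, so the three terms containing $S_\ep'$ have a nonpositive sum. Adding, we obtain
\[
(\partial_t+\partial_s)E\le(\nabla_X+\nabla_Y)^2(U-V)^+.
\]
An approximate identity in $t-s$ identifies the two time variables. As a function of $(X,Y)$, $E$ is weakly continuous in time, so we may integrate between any two times. An approximate identity in $X-Y$ then finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:static}]
Let $D=B_2\cap\{y<\lambda-\delta\}$. In $D$, the function $u$ differs from a nonnegative harmonic function $h$ by at most $C\delta m$. Choose a smooth domain $D'$, with uniformly controlled geometry, such that $D\cap B_{7/4}\subset D'\subset D$. Its Poisson kernel with pole $-e_d/2$ is bounded below. Hence $\int_{D'}h\le Ch(-e_d/2)$, and $\int_{D\cap B_{7/4}}u\le Cm$.

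The rest of the support of $u$ lies in a strip of width $2\delta$. So the mean value inequality gives, for $\frac32\le r<r'\le\frac74$,
\[
\sup_{B_r}u\le C(r'-r)^{-d}\Big(m+\delta\sup_{B_{r'}}u\Big).
\]
It also gives $\sup_{B_{7/4}}u\le C\delta^{-k}m$. After $k$ iterations, $u\le Cm$ in $B_{3/2}$. A barrier in $B_{3/2}\cap\{y<\lambda+\delta\}$ then shows that $u\le Cm(\lambda+\delta-y)^+$ in $B_{5/4}$. In particular $u\le Cm\delta$ on the strip in $B_{5/4}$.

Let $\hat u$ be harmonic in $D\cap B_{5/4}$, equal to $u$ on the curved part of the boundary and to $0$ on the flat part. Then $0\le\hat u\le Cm$ and $|u-\hat u|\le Cm\delta$, so $\hat u(-e_d/2)\ge m/2$. By Hopf's lemma, $A=-\partial_y\hat u((\lambda-\delta)e_d)$ is comparable to $m$. Odd reflection and Taylor's formula give the stated estimate.
\end{proof}

\end{document}
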